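\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\eps{\epsilon}
\def\Psieps{\Psi_{\eps}}
\def\Heps{H_\eps}
\def\Weps{W_{\eps}}
\def\calS{\mathcal{S}}
\def\calP{\mathcal{P}}
\def\calG{\mathcal{G}}
\def\calB{\mathcal{B}}
\def\calM{\mathcal{M}}
\def\calE{\mathcal{E}}
\def\calL{\mathcal{L}}
\def\calR{\mathcal{R}}
\def\calU{\mathcal{U}}
\def\L{\mathrm{L}}
\def\H{\mathrm{H}}
\def\W{\mathrm{W}}
\def\Ce{\mathrm{C}}
\def\d{\,\mathrm{d}}
\def\dd{\mathrm{d}}
\def\dist{\mathrm{dist}}
\def\supp{\mathrm{supp}\,}
\def\Op{\mathrm{Op}}
\def\qed{\hfill$\square$}
\begin{document}
\begin{center}
{\LARGE \bf The classical limit of} \\
{\LARGE \bf quantum many-body dynamics} \\
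{\LARGE \bf with Coulomb interactions of arbitrary sign}
\\[5mm]
{Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We determine the classical limit, globally in time, of the many-body Schr\"odinger equation with Coulomb or Newtonian interactions, for any number of particles and any masses and signs. The Wigner measure follows Newton's equations, is reflected at binary collisions (simultaneous ones included), and never returns once it has reached infinity. The only initial points excluded are those leading to a collision of three or more particles. They form a null set, and for them the limit need not be determined by the initial Wigner measure.
\end{abstract}

\section{Introduction}

For smooth potentials, the Wigner transforms of solutions to the semiclassical Schr\"odinger equation converge to a measure which is carried along by the classical flow \cite{LP,Ge}. Ambrosio, Friesecke and Giannoulis \cite{AFG} extended this theory to many particles with \emph{repulsive} Coulomb interactions. They showed that no probability is lost, that none collects at the singularities, and that the Liouville equation holds. Uniqueness of the limit in the presence of rough additional forces was then studied in \cite{AFFGP,FLP}. As explained in \cite[Section 5]{AFG}, the underlying estimate depends on the sign of the interaction.

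Systems of electrons and nuclei, and gravitating systems, have \emph{attractive} singularities. The energy then neither keeps the particles apart nor bounds their velocities, and three new things can happen. Two particles can collide. Three or more can collide, after which the classical motion has in general no natural continuation \cite{Mc74}. Finally, particles can reach infinity in finite time \cite{MM,Xia,Xue}. Whether such escape has probability zero is the first problem on Simon's list \cite{Si}. It is known for at most four gravitating bodies \cite{Sa77} and open in general; see \cite{Qu} for recent progress. The Liouville equation does not prevent escaped mass from re-entering, and the quantum evolution is unitary for all times. So local arguments do not identify the limit even for smooth initial densities.

The earlier results on attractive collisions known to us concern one particle and fixed centres. G\'erard and Knauf \cite{GK}, Keraani \cite{Ke}, and Castella, Jecko and Knauf \cite{CJK} propagate wave front sets and Wigner measures through such collisions, and Lohr \cite{Lo} has recently studied semiclassical measures by Moser's regularization. In that setting a change of coordinates and of time makes the collision a regular point. For many particles this device is insufficient: the passage through two simultaneous binary collisions need not be smooth \cite{MS}.

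Here we identify the limit for any number of particles and for all times, without assuming anything about the measure of the escaping orbits. There are two main new ingredients. The first is an a priori estimate which survives repeated application of the resolvents and Runge--Lenz vectors of all colliding pairs. It yields a Liouville equation \emph{across} binary collisions. The second is a no-return estimate which is uniform in the semiclassical parameter $\eps$, although the momenta may be as large as $1/\eps$. The rest of this Introduction contains the precise statements.
\\[2mm]
{\bf Quantum dynamics}
We consider
\begin{equation}\tag{SE}\label{SE}
 i\eps\partial_t\Psieps=\Heps\Psieps,\qquad \Psieps(0)=\Psieps^0\in\L^2(\R^d),\qquad \Heps=-\frac{\eps^2}{2}\Delta+U,
\end{equation}
with $0<\eps\le1$ and
\be\label{U}
 U(x)=U_b(x)-\sum_\alpha\frac{Z_\alpha}{|\pi_\alpha x|},\qquad U_b\in\W^{2,\infty}(\R^d;\R),\quad Z_\alpha\in\R\setminus\{0\}.
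\ee
The sum is finite, and $\pi_\alpha:\R^d\to\R^3$ are linear maps with $\pi_\alpha\pi_\alpha^T=I$. We call $\alpha$ a \emph{pair}, and say that it is attractive if $Z_\alpha>0$. The operator $\Heps$ is self-adjoint on $\H^2(\R^d)$ \cite{Ka}.

For $N$ particles with masses $m_i$, positions $R_i$ and pair energies $C_{ij}/|R_i-R_j|$, take $x=(\sqrt{m_i}R_i)_{i\le N}$, $\pi_{ij}x=\sqrt{\mu_{ij}}(R_i-R_j)$ and $Z_{ij}=-\sqrt{\mu_{ij}}C_{ij}$, where $\mu_{ij}$ is the reduced mass. Atoms with a clamped nucleus are also of the form \eqref{U}.
\\[2mm]
{\bf Wigner measures}
The Wigner transform of the solution is
$$
 \Weps(x,p,t)=\frac1{(2\pi)^d}\int_{\R^d}\Psieps(x+\tfrac{\eps y}2,t)\,\overline{\Psieps(x-\tfrac{\eps y}2,t)}\,e^{-ip\cdot y}\d y .
$$
We recall three facts from \cite{LP}, valid for normalized states and fixed $t$. The family $\Weps(t)$ is relatively compact in $\mathcal D'(\R^{2d})$. Its limit points as $\eps\to0$ are nonnegative measures. The $x$-marginal of a limit point is bounded above by any weak* limit of $|\Psieps(t)|^2$ along the same sequence.
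\\[2mm]
{\bf Classical dynamics}
Newton's equations are
\begin{equation}\tag{NE}\label{NE}
 \dot x=p,\qquad \dot p=-\nabla U(x),
\end{equation}
and we write $X=p\cdot\nabla_x-\nabla U\cdot\nabla_p$. Put
$$
 J(x)=\{\alpha:\pi_\alpha x=0\},\qquad \calS=\{x:J(x)\ne\emptyset\},\qquad \calP=(\R^d\setminus\calS)\times\R^d .
$$
Two pairs are \emph{orthogonal} if $\pi_\alpha\pi_\beta^T=0$; for particles of finite mass this means that they are disjoint. A point $x\in\calS$ is a \emph{binary collision} if the pairs in $J(x)$ are mutually orthogonal, and a \emph{multiple collision} otherwise. Thus any number of disjoint pairs may take part in a binary collision.

The relative position, momentum, energy and Runge--Lenz vector of a pair are
$$
 y_\alpha=\pi_\alpha x,\quad \eta_\alpha=\pi_\alpha p,\quad K_\alpha=\frac{|\eta_\alpha|^2}2-\frac{Z_\alpha}{|y_\alpha|},\quad
 A_\alpha=\eta_\alpha\times(y_\alpha\times\eta_\alpha)-Z_\alpha\frac{y_\alpha}{|y_\alpha|}.
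$$
A set $J$ of mutually orthogonal pairs gives orthonormal coordinates $x=((y_\alpha)_{\alpha\in J},x')$, $p=((\eta_\alpha)_{\alpha\in J},p')$. The following is the many-body version of a notion used for the forced Kepler problem \cite{BOZ}.

\begin{definition}
A {\em regularized solution} is a continuous path $x(t)$ which meets $\calS$ at a locally finite set of times, and only in binary collisions, and which solves \eqref{NE} at all other times. At each collision time $t_*$ we require, with $J=J(x(t_*))$, that $p'$, $K_\alpha$ and $y_\alpha/|y_\alpha|$ $(\alpha\in J)$ have finite two-sided limits.
\end{definition}

So each colliding pair flies back in the direction it came from, with the same energy. By Lemma \ref{L:flow}, every $z\in\calP$ is the initial point of a unique maximal regularized solution $x(t,z)$, $0\le t<T(z)$. Moreover, for each $t\ge0$ the set $\calP$ is the disjoint union of the Borel sets
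\begin{align*}
 \calG_t&=\{z: T(z)>t,\ x(t,z)\notin\calS\},\\
 \calB_t&=\{z: T(z)>t,\ x(t,z)\text{ is a binary collision}\},\\
 \calM_t&=\{z: T(z)\le t,\ x(s,z)\text{ tends to a multiple collision as }s\uparrow T(z)\},\\
 \calE_t&=\{z: T(z)\le t,\ |x(s,z)|\to\infty\text{ as }s\uparrow T(z)\}.
\end{align*}
For $z\in\calG_t$ we put $\Phi_t(z)=(x(t,z),\dot x(t,z))$.
\\[2mm]
{\bf Main result}
We consider $t\ge0$; negative times follow by time reversal.

\begin{theorem}\label{main}
Let $U$ be as in \eqref{U}. Suppose that $\|\Psieps^0\|=1$ and that $\Weps(0)$ converges in $\mathcal D'(\R^{2d})$ to a probability measure $W^0$ concentrated on $\calP$. For $t\ge0$ let
$$
 W(t):=(\Phi_t)_\#\bigl(W^0|_{\calG_t}\bigr).
$$
(i) (Transport through collisions) Every limit point of $\Weps(t)$ is $\ge W(t)$.
\\[1mm]
(ii) (No return from infinity) For every $R>0$,
$$
 \limsup_{\eps\to0}\int_{|x|<R}|\Psieps(x,t)|^2\d x\le1-W^0(\calE_t).
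$$
(iii) (Classical limit) Every limit point of $\Weps(t)$ exceeds $W(t)$ by a measure of mass at most $W^0(\calB_t\cup\calM_t)$. If this number is zero, then $\Weps(t)\to W(t)$ in $\mathcal D'(\R^{2d})$, and $|\Psieps(t)|^2$ converges weak* to the $x$-marginal of $W(t)$.
\\[1mm]
(iv) (Exceptional sets) $W^0(\calB_t)=0$ for all but countably many $t$, and $\bigcup_t(\calB_t\cup\calM_t)$ has Lebesgue measure zero. In particular, $\Weps(t)\to W(t)$ for all $t\ge0$ whenever $W^0$ is absolutely continuous.
\end{theorem}

The contribution of multiple collisions in (iii) cannot be removed or reduced.

\begin{theorem}\label{sharp}
Let $U=-2/|x_1|-2/|x_2|+1/|x_1-x_2|$ be the helium potential on $\R^6$. There are $z_0\in\calM_1$ and $z_1\in\calP$ such that for every $s\in[0,1]$ some family of normalized initial data satisfies $\Weps(0)\to\delta_{z_0}$ and $\Weps(2)\to s\,\delta_{z_1}$.
\end{theorem}
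{\bf Remarks}
1) Theorem \ref{main} requires no averaging over initial data, no energy bound and no rate of convergence of $\Weps(0)$. It applies, for instance, to a single wave packet aimed exactly at a simultaneous binary collision. The proof works unchanged for $\ell^2$-valued wave functions, and so for density matrices.
\\[2mm]
2) If all pairs are repulsive, then $\calG_t=\calP$ and $W(t)$ is a probability measure, in agreement with \cite{AFG}, where rougher $U_b$ are allowed. With attraction, loss of mass does occur. A wave packet started on one of the escaping orbits of \cite{Xia,Xue} follows that orbit to infinity, and its limit is zero at all later times.
\\[2mm]
3) Let $W^0$ have a positive density. By (iii) and (iv), the densities $|\Psieps(t)|^2$ are tight for every $t$ if and only if almost every classical solution is global. Simon's problem is therefore equivalent to a tightness property of the Schr\"odinger equation. We do not decide it; the limit is identified in either case.
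\\[2mm]
4) For three particles with $U_b=0$, the set $\calE_t$ is empty, and the angular momentum about the centre of mass vanishes on $\calM_t$ (Lemma \ref{L:three}). If this angular momentum is nonzero $W^0$-almost everywhere, quantum mechanics thus selects Sundman's global continuation of the three-body motion.
\\[2mm]
5) Systems with several \emph{clamped} nuclei are not of the form \eqref{U} and are not covered. Lemma \ref{L:convex} uses that the collision planes have a common point.

\section{Collision-regularized classical dynamics}

The results of this section are versions of known facts. The convex function below comes from many-body scattering theory \cite{Gr,Ya,DG}. For binary collisions see \cite{Sp,SL}, for von Zeipel's alternative see \cite{Mc86}, and for the improbability of collisions see \cite{Sa71,FK}. We give proofs because we need these facts for \eqref{U} and for regularized solutions.

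\begin{lemma}\label{L:convex}
For every $R>0$ there is a smooth convex function $h$ on $\R^d$ such that $h-|x|$ and all derivatives of $h$ of order $\ge1$ are bounded, $h$ is constant on $\{|x|\le R\}$, and $\pi_\alpha\nabla h(x)=0$ whenever $|\pi_\alpha x|\le1$.
\end{lemma}
{\bf Proof} Let $Y$ range over $\R^d$, $\{0\}$ and all intersections of the spaces $\ker\pi_\alpha$. There is a constant $C_0$ with $\dist(x,Y\cap Y')^2\le C_0(\dist(x,Y)^2+\dist(x,Y')^2)$ for any two of them. For large $\Lambda$ put $c_Y=\Lambda^{\mathrm{codim}\,Y}$ and
$$
 h_0(x)=\max_Y\bigl(|x|^2-\dist(x,Y)^2+c_Y\bigr)^{1/2}.
$$
Each entry is a convex, $1$-Lipschitz function of the projection of $x$ onto $Y$, and $h_0-|x|$ is bounded. For $|x|\le R+1$ the maximum is attained at $Y=\{0\}$.

Let $Y$ be a maximizer at $x$. Comparison with $\R^d$ gives $\dist(x,Y)^2\le c_Y$. If $|\pi_\alpha x|\le2$ and $Y\not\subset\ker\pi_\alpha$, then $Y'=Y\cap\ker\pi_\alpha$ satisfies
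$$
 c_{Y'}-\dist(x,Y')^2\ge(\Lambda-5C_0)c_Y>c_Y,
$$
contradicting maximality. Hence on $\{|\pi_\alpha x|\le2\}$ the function $h_0$ depends only on the projection of $x$ onto $\ker\pi_\alpha$. Let $h$ be its convolution with a nonnegative mollifier supported in the unit ball.\qed
\\[2mm]
Along a regularized solution, $M:=\nabla h(x)\cdot p$ is continuous at collisions, because it involves only $p'$ there. Between collisions,
\be\label{Mdot}
 \dot M=p\cdot\nabla^2h\,p-\nabla h\cdot\nabla U,\qquad\text{where }\nabla h\cdot\nabla U\in\L^\infty(\R^d).
\ee

Near a binary collision $x_*$, with $J=J(x_*)$, the acceleration $\ddot x'$ is bounded. Each pair in $J$ solves $\ddot y=-Zy/|y|^3+F$ with $F$ bounded, where we drop the index $\alpha$. Consequently
\be\label{virial}
 \dot K=F\cdot\eta,\qquad \frac{\dd^2}{\dd t^2}\frac{|y|^2}2=\frac{\dd}{\dd t}(y\cdot\eta)=\frac{|\eta|^2}2+K+F\cdot y .
\ee

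\begin{lemma}\label{L:eject}
Let $x_*$ be a binary collision and $J=J(x_*)$.
\\[1mm]
(i) Let $x(t)$ be a collision-free solution for small $t>0$, with $x(t)\to x_*$ as $t\downarrow0$ and $K_\alpha$ bounded for $\alpha\in J$. Then $Z_\alpha>0$, and $p'$, $K_\alpha$, $y_\alpha/|y_\alpha|$ have limits $p'_*$, $K_{\alpha*}$, $n_\alpha$. Moreover $A_\alpha\to-Z_\alpha n_\alpha$.
\\[1mm]
(ii) If all pairs in $J$ are attractive, then any prescribed limits $p'_*$, $K_{\alpha*}$, $n_\alpha$ are attained by exactly one such solution.
\end{lemma}
{\bf Proof} (i) Fix a pair and let $r=|y|$. Since $|\eta|^2=2K+2Z/r$, we have $Z>0$ and $|\eta|\asymp r^{-1/2}$. Hence $r\le Ct^{2/3}$ and $|y||\eta|\to0$. Integrating \eqref{virial} twice gives $r\ge ct^{2/3}$. Therefore $K=K_*+O(t^{2/3})$.

The angular momentum $L=y\times\eta$ satisfies $\dot L=y\times F$, so $L=O(t^{5/3})$. The vector $y/r$ moves with speed $|L|/r^2$, so $y/r=n+O(t^{4/3})$. Also $\eta\times L\to0$. This proves (i).

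(ii) Let $r_*(t)$ solve $\dot r_*=(2Z/r_*+2K_*)^{1/2}$, $r_*(0)=0$, so that $r_*^3\sim\frac92Zt^2$. For a solution as in (i) we have $\dot r>0$ and
$$
 \dot r^2=2K+2Z/r-|L|^2/r^2=(2Z/r+2K_*)(1+O(r^2)).
$$
Thus $r(t)=r_*(t+O(t^{7/3}))=r_*(t)+O(t^2)$. It follows that
$$
 x(t)=\bigl((r_{\alpha*}(t)n_\alpha)_{\alpha\in J},\,x'_*+tp'_*\bigr)+\xi(t),\qquad \xi=O(t^2).
$$
In terms of $\xi$, Newton's equations read $\ddot\xi=G(t,\xi)$ with $|G(t,0)|\le C_1$. The Hessian of $Z/|y|$ has norm $2Z/r^3\sim\frac49t^{-2}$. So for any $B\ge C_1$ and small $t$, the map $G(t,\cdot)$ has Lipschitz constant at most $\frac12t^{-2}$ on $\{|\xi|\le Bt^2\}$. On a short time interval,
$$
 \xi\mapsto\int_0^t(t-s)\,G(s,\xi(s))\d s
$$
is therefore a contraction of the ball of radius $B$ in the norm $\sup|\xi(t)|/t^2$. Every solution with $\xi=O(t^2)$ is a fixed point for large $B$, which gives uniqueness. Conversely, the fixed point has $\xi=O(t^2)$ and $\dot\xi=O(t)$, and so attains the prescribed limits.\qed

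\begin{lemma}\label{L:flow}
Every $z\in\calP$ is the initial point of a unique maximal regularized solution on an interval $[0,T(z))$. If $T=T(z)<\infty$, then as $t\uparrow T$ either $x(t)$ tends to a multiple collision, or $|x(t)|\to\infty$ and $M\to+\infty$. The collision times, $T$ and $\Phi_t$ are Borel functions of $z$, and $\Phi_t$ is injective on $\calG_t$.
\end{lemma}
{\bf Proof} Uniqueness in both time directions, and hence injectivity, follow from Lemma \ref{L:eject}. Let $T<\infty$. By \eqref{Mdot}, $h(x(t))+Ct^2$ is convex. So either $|x(t)|\to\infty$ and $M\to+\infty$, or $x(t)$ is bounded. Assume the latter.

We first show that $x(t)$ converges. The convexity argument also applies to $\delta h(x/\delta)$, which tends to $|x|$ uniformly as $\delta\to0$. Hence $|x(t)|$ converges, and the set $\omega$ of accumulation points lies on a sphere. Choose $x_*\in\omega$ with $J(x_*)$ minimal, and let $Y=\bigcap_{\alpha\in J(x_*)}\ker\pi_\alpha$. In a small closed ball around $x_*$ we have $\omega\subset Y$, and the projection of $x(t)$ onto $Y$ is $\Ce^1$ with bounded acceleration. If $x(t)$ did not converge, the ball could be chosen so that the path crosses from near its centre to its boundary infinitely often, in times tending to zero. A subsequence of these crossings would converge to a nontrivial straight segment in $\omega$, which is impossible.

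So $x(t)\to x_*$, and $x_*\in\calS$ by maximality. Suppose that $x_*$ is a binary collision. Fix a pair in $J(x_*)$ and $t_0$ close to $T$, and put $k(t)=1+\sup_{[t_0,t]}|K|$. Both $K$ and $y\cdot\eta$ are continuous at collisions, and $|y\cdot\eta|\le C\sqrt{k|y|}$. Thus \eqref{virial} gives first $\int_{t_0}^t|\eta|^2\le Ck$ and then $k\le C+C\sqrt k$. So $K$ is bounded, $Z>0$, $|\eta|\to\infty$, and $y\cdot\eta$ increases strictly to $0$. In particular the pair has no collisions just before $T$. Lemma \ref{L:eject} now continues the solution beyond $T$, a contradiction.

Finally, the first collision time is Borel in $z$. The collision data are pointwise limits of Borel functions, and the outgoing solution is obtained from them by Picard iteration. Measurability follows by induction on the number of collisions.\qed

\begin{lemma}\label{L:null}
The set of $z\in\calP$ whose solution meets or converges to a point of $\calS$ in finite time has Lebesgue measure zero.
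\end{lemma}
{\bf Proof} Let a regularized solution tend to $x_*\in\calS$ as $t\uparrow t_*$, and let $J=J(x_*)$. Write $x=(y,x')$, $p=(\eta,p')$, where $x'$ is the component in $\bigcap_J\ker\pi_\alpha$ and $y\in\R^n$, $n\ge3$. Near $t_*$ the momentum $p'$ is bounded. By energy conservation, so is $K=\frac12|\eta|^2-\sum_JZ_\alpha/|y_\alpha|$. The second identity in \eqref{virial} holds by homogeneity. If $\int^{t_*}|\eta|^2$ were infinite, then $\frac{\dd}{\dd t}|y|^2\to+\infty$, contradicting $y\to0$. Hence
\be\label{L2}
 \int^{t_*}|\eta|^2\d t<\infty,\qquad |y(t)|^2=o(t_*-t).
\ee

Let $E$ be the set of $z$ whose \emph{first} collision has this set $J$, $t_*\le k$ and $\limsup(|K|+|x'|+|p'|)<k$. It suffices to show $|E|=0$. For $\kappa>0$ the set
$$
 \Omega_\tau=\{|y|^2\le\kappa\tau,\ |\eta|^2\le1/\tau,\ |K|+|x'|+|p'|\le k\}
$$
has volume at most $C_k(\kappa\tau)^{n/2}\tau^{-(n-2)/2}=C_k\kappa^{n/2}\tau$. By \eqref{L2}, each orbit from $E$ spends at least half of $[t_*-\tau,t_*]$ in $\Omega_\tau$ once $\tau$ is small. The collision-free flow preserves volume, so Fatou's lemma gives
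$$
 \frac{|E|}2\le\liminf_{\tau\to0}\frac1\tau\int_E\int_0^{t_*(z)}1_{\Omega_\tau}(\Phi_t(z))\d t\d z\le k\,C_k\kappa^{n/2}.
$$
Now let $\kappa\to0$.\qed

\begin{lemma}\label{L:three} (Painlev\'e, Sundman)
For three particles with $U_b=0$, the set $\calE_t$ is empty and the angular momentum $L$ about the centre of mass vanishes on $\calM_t$.
\end{lemma}
{\bf Proof} Suppose $|x|\to\infty$ as $t\uparrow T<\infty$. If all three distances are $\ge1$ at some time, energy conservation lets the solution continue for a fixed further time. So near $T$ one distance is $<1$, and by continuity it always belongs to the same pair. The third particle and the centre of mass of that pair then have bounded acceleration, which contradicts $|x|\to\infty$. At a multiple collision all three particles meet, and the conserved quantity $|L|\le|y||\eta|$ must vanish by \eqref{L2}.\qed

\section{Wigner measures away from collisions}

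Put $\hat p=-i\eps\nabla$. For $a\in\Ce_0^\infty(\calP)$ let $\Op(a)=\rho\,a^w(x,\hat p)\,\rho$. Here $a^w$ is the Weyl quantization, and $\rho\in\Ce_0^\infty(\R^d\setminus\calS)$ is real and equals $1$ near the $x$-projection of $\supp a$. The cutoff changes the operator only by $O(\eps^\infty)$, so $\langle\Psieps,\Op(a)\Psieps\rangle=\int a\Weps+O(\eps^\infty)$.

Let $\hat q$ be a semiclassical differential operator with principal symbol $q$ and coefficients smooth outside $\calS$. The standard calculus \cite{Zw} gives $\limsup_{\eps\to0}\|\Op(a)\|\le\sup|a|$ and, with errors $O(\eps)$ in operator norm,
\begin{gather}
 \Op(a)\Op(b)\approx\Op(ab),\qquad \hat q\,\Op(a)\approx\Op(qa)\approx\Op(a)\,\hat q,\label{calc}\\
 \tfrac i\eps[\Heps,\Op(a)]\approx\Op(p\cdot\nabla_xa)-\nabla U\cdot\Op(\nabla_pa).\label{comm}
\end{gather}
For the potential term in \eqref{comm}, insert $U(x)-U(y)=\nabla U(x)\cdot(x-y)+O(|x-y|^2)$ into the integral kernel and apply Schur's test.

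Fix cutoffs $a_n(x,p)=\rho_n(x)\kappa(p/n)$ in $\Ce_0^\infty(\calP)$ with $0\le\rho_n,\kappa\le1$, $\kappa=1$ on the unit ball, and $\rho_n=1$ on $\{|x|\le n,\ \dist(x,\calS)\ge1/n\}$. Since $W^0(\calP)=1$,
\be\label{tight0}
 \lim_{n\to\infty}\limsup_{\eps\to0}\|(1-\Op(a_n))\Psieps^0\|=0 .
\ee
We may therefore replace $\Psieps^0$ by the normalization of $\Op(a_{n(\eps)})\Psieps^0$, with $n(\eps)\to\infty$ slowly. By unitarity this changes the solution by $o(1)$ in norm, uniformly in time. From now on we thus assume $\Psieps^0\in\H^2$ and $\eps^2\|\Heps\Psieps^0\|\le C$. Energy conservation and Hardy's inequality give $\frac12\|\hat p\Psieps\|^2\le C\eps^{-2}+C\eps^{-1}\|\hat p\Psieps\|$, that is,
\be\label{crude}
 \sup_t\|\hat p\,\Psieps(t)\|\le C/\eps .
\ee
This is the only global bound on the kinetic energy that we use.

By \eqref{comm}, the functions $t\mapsto\langle\Psieps(t),\Op(a)\Psieps(t)\rangle$ are uniformly Lipschitz. Every sequence $\eps\to0$ therefore has a subsequence along which
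$$
 \langle\Psieps(t),\Op(a)\Psieps(t)\rangle\to\int_\calP a\d\mu_t\qquad\text{for all $t$ and all }a\in\Ce_0^\infty(\calP).
$$
The $\mu_t$ are nonnegative measures on $\calP$ of mass at most one, weak* continuous in $t$, and $\mu_0=W^0$. We fix such a subsequence.

A bounded family $v=v_\eps\in\L^2(\R^d)$ is said to have the \emph{symbol} $b\in\Ce^\infty(\calP)$ at time $t$ if $\|\Op(a)v-\Op(ab)\Psieps(t)\|\to0$ for all $a\in\Ce_0^\infty(\calP)$.

\begin{lemma}\label{L:symbol}
Let $v,v'$ have symbols $b,b'$ at time $t$.
\\[1mm]
(i) $\langle v,\Op(a)v'\rangle\to\int a\,\bar bb'\d\mu_t$ and $\langle v,\frac i\eps[\Heps,\Op(a)]v'\rangle\to\int(Xa)\,\bar bb'\d\mu_t$.
\\[1mm]
(ii) If $v\in\H^1$ and $S(x)\ge0$ is a smooth bounded symmetric matrix, then
$$\liminf_{\eps\to0}\langle\hat pv,S\hat pv\rangle\ge\int p\cdot Sp\,|b|^2\d\mu_t.$$
(iii) If $\hat qv$ is bounded in $\L^2$, it has symbol $qb$. If $\hat q$ is self-adjoint and $g$ is smooth and vanishes at infinity, then $g(\hat q)v$ has symbol $g(q)b$.
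\end{lemma}
{\bf Proof} (i) Insert $\Op(\tilde a)$ on both sides, with $\tilde a=1$ on $\supp a$, and use \eqref{calc} and \eqref{comm}. The continuous function $\nabla U$ is approximated uniformly on compact sets by smooth ones.

(ii) By positivity, $\langle\hat pv,S\hat pv\rangle\ge2\,\mathrm{Re}\langle\hat pv,S\hat pw\rangle-\langle\hat pw,S\hat pw\rangle$ with $w=\Op(a_n)v$. The right side tends to $\int(2a_n-a_n^2)\,p\cdot Sp\,|b|^2\d\mu_t$. Apply Fatou's lemma in $n$.

(iii) The first claim is \eqref{calc}. For $g(s)=(s\pm i)^{-1}$ apply \eqref{calc} to $a/(q\pm i)$. The general case follows from the Stone--Weierstrass theorem.\qed
\\[2mm]
Taking $v=v'=\Psieps(t)$ in (i) gives the Liouville equation
\begin{equation}\tag{LE}\label{LE}
 \int_\R\int_\calP\bigl(\theta'(t)f+\theta(t)Xf\bigr)\d\mu_t\d t=0\qquad\text{for all }\theta\in\Ce_0^\infty(\R),
\end{equation}
so far for $f\in\Ce_0^\infty(\calP)$ only.

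\section{Justification of the regularized flow}

We now extend \eqref{LE} to functions which see the energy and the direction of a colliding pair.

A \emph{chart} consists of a set $J$ of mutually orthogonal attractive pairs, possibly empty, and a cutoff $\chi(x)=\chi_0(x')\prod_{\alpha\in J}\chi_\alpha(y_\alpha)$. The factors are smooth, compactly supported and take values in $[0,1]$. We require $\chi_\alpha=1$ near $0$ for $\alpha\in J$, and
$$
 \supp\chi\subset\Omega_J:=\{x:J(x)\subset J\}.
$$
The \emph{domain} of the chart is $O=\{\chi>0\}$, and we put $\calP_O=\calP\cap(O\times\R^d)$. By Lemma \ref{L:eject}(i), countably many chart domains cover all points that regularized solutions can visit.

We treat $x'$ as an additional ``pair'' with index $0$: thus $\bar J=J\cup\{0\}$, $y_0=x'$, $\eta_0=p'$ and $K_0=\frac12|p'|^2$. Put
$$
 b_0=\chi\prod_{\alpha\in\bar J}(K_\alpha-i)^{-1},\qquad \beta=|b_0|^2 .
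$$
Let $\mathfrak A$ be the algebra of functions on $\calP$ generated by the smooth functions of $x\in\R^d$ and by the functions $(K_\alpha\pm i)^{-1}q$, where $q$ is $1$ or a component of
\be\label{gens}
 A_\alpha\ \text{ or }\ |y_\alpha|^2\eta_\alpha\quad(\alpha\in J),\qquad\qquad p'\quad(\alpha=0).
\ee
On $\calP_O$ we have $|y_\alpha||\eta_\alpha|^2\le C(1+|K_\alpha|)$ for $\alpha\in J$, and $XK_\alpha$, $XA_\alpha$ are $O(|\eta_\alpha|)$. Hence every $b\in\mathfrak A$ is bounded on $\calP_O$, with $|Xb|\le C(1+|p|)$ there. Using also that $\chi_\alpha$ is constant near $0$, we obtain
\be\label{Xbound}
 |X(\beta b)|\le C(1+\beta|p|)\quad\text{on }\calP .
\ee
The proof of the following a priori estimate is postponed to Section \ref{S:apriori}.

\begin{lemma}\label{L:apriori}
Fix a chart, a compact time interval $I$ and $b\in\mathfrak A$. There are functions $v=v_\eps\in\Ce(I;\H^2)\cap\Ce^1(I;\L^2)$, supported in a fixed compact subset of $\Omega_J$, such that $v(t)$ has symbol $b\,b_0$ at each time $t\in I$ and, uniformly in $\eps$,
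$$
 \sup_I\|v\|^2+\int_I\Bigl(\|\hat pv\|^2+\sum_{\alpha\in J}\bigl\||y_\alpha|^{-1/2}v\bigr\|^2+\bigl\|(\partial_t+\tfrac i\eps\Heps)v\bigr\|^2\Bigr)\dd t\le C .
$$
\end{lemma}
{\bf Proof of Theorem \ref{main} (i)} It suffices to show that
\be\label{lower}
 \mu_t\ge(\Phi_t)_\#(W^0|_{\calG_t})\qquad\text{for all }t\ge0 .
\ee
In the first two steps we fix a chart and a compact interval $I$.
\\[2mm]
{\bf Step 1: The Liouville equation across binary collisions}\\[1mm]
We claim that \eqref{LE} holds for $f=\beta b$ with any $b\in\mathfrak A$. Let $\supp\theta\subset I$, and let $v,v'$ be given by Lemma \ref{L:apriori} with symbols $b_0$ and $bb_0$. By Lemma \ref{L:symbol}(ii),
\be\label{kin}
 \int_I\int_\calP\beta|p|^2\d\mu_t\d t<\infty .
\ee
Put $B_n=1-\Op(a_n)=1-\rho_n\kappa(\hat p/n)+O(\eps)$. For large $n$, the bounds on $\hat pv$ and $|y_\alpha|^{-1/2}v$, and those for $v'$, give
$$
 \limsup_{\eps\to0}\int_I\bigl(\|B_nv\|^2+\|B_nv'\|^2\bigr)\dd t\le C/n .
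$$
With $\calL=\partial_t+\frac i\eps\Heps$ we have
$$
 \langle v,\tfrac i\eps[\Heps,\Op(a_n)]v'\rangle=\langle\calL v,B_nv'\rangle+\langle B_nv,\calL v'\rangle-\frac{\dd}{\dd t}\langle v,B_nv'\rangle .
$$
Multiply by $\theta$, integrate, and let $\eps\to0$. Since $\calL v$ and $\calL v'$ are bounded in $\L^2(I;\L^2)$, Lemma \ref{L:symbol}(i) yields
$$
 \Bigl|\int_I\theta\int_\calP f\,Xa_n\d\mu_t\d t\Bigr|\le Cn^{-1/2}.
$$
Now apply \eqref{LE} to $fa_n$ and let $n\to\infty$. The term containing $Xa_n$ disappears. The other terms converge by dominated convergence, using \eqref{Xbound} and \eqref{kin}. This proves the claim.
\\[2mm]
{\bf Step 2: Decomposition into regularized solutions}\\[1mm]
Let $b_1=1$, and let $b_2,\dots,b_k$ be the coordinates of $x$ and the real and imaginary parts of the generators $(K_\alpha-i)^{-1}q$. Define
$$
 \Theta=(\beta b_1,\dots,\beta b_k):\calP\to\R^k ,
$$
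and let $\Sigma$ be the closure of its image, a compact set. Outside $\calP_O$ both $\Theta$ and $X\Theta$ vanish.

We have $|\Theta|\le C\beta$, $\beta\le\chi^2$ and $\beta\le|K_\alpha-i|^{-2}$. Consequently the quantities
\be\label{coords}
 x,\quad p',\quad K_\alpha,\quad A_\alpha,\quad |y_\alpha|^2\eta_\alpha\qquad(\alpha\in J)
\ee
are rational functions of $\Theta$ which are smooth near $\Sigma\setminus\{0\}$, and $x\in O$ on that set. They determine $p$ continuously where $x\notin\calS$. Hence $\Theta$ is a homeomorphism of $\calP_O$ onto the relatively open subset $\Sigma'$ of $\Sigma\setminus\{0\}$ on which $x\notin\calS$.

Define probability measures and a vector field on $\R^k$ by
$$
 \nu_t=\Theta_\#\mu_t+(1-\mu_t(\calP))\,\delta_0,\qquad u=(X\Theta)\circ\Theta^{-1}\text{ on }\Sigma',\quad u=0\text{ elsewhere}.
$$
(Adding a point at infinity in this way is familiar from transport theory \cite{ACF}.) Every polynomial in $\Theta$ without constant term has the form $\beta b$ with $b\in\mathfrak A$. So by Step 1, $\partial_t\nu_t+\mathrm{div}(u\nu_t)=0$ holds when tested with polynomials, and then in distributions by $\Ce^1$ approximation. By \eqref{Xbound} and \eqref{kin}, $\int_I\int|u|^2\d\nu_t\d t<\infty$.

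Under these hypotheses the superposition principle \cite[Lemma 8.1.2, Theorem 8.2.1]{AGS} provides a probability measure $\mathbb P$ on $\Ce(I;\R^k)$ with two properties. It is concentrated on absolutely continuous solutions of $\dot\gamma=u(\gamma)$, and $\gamma(t)$ has law $\nu_t$ for almost every $t$. It follows that almost every path stays in $\Sigma$, and lies in $\Sigma'\cup\{0\}$ for almost every $t$. Since $\mu_t$ is weak* continuous, the law of $\gamma(t)$ agrees on $\Sigma'$ with $\Theta_\#\mu_t$ for \emph{every} $t$.

Consider such a path on a compact interval where $\gamma\ne0$. The quantities \eqref{coords} are absolutely continuous along it, and by the chain rule their derivatives are almost everywhere those prescribed by \eqref{NE}. For $\alpha\in J$, the zeros of $y_\alpha$ form a closed null set. If they accumulated, there would be arbitrarily short intervals on which $y_\alpha$ vanishes exactly at the endpoints. On such an interval $\eta_\alpha$ is locally absolutely continuous, $K_\alpha$ is bounded and $|\eta_\alpha|$ is large. By \eqref{virial}, $|y_\alpha|^2$ would be convex there, which is absurd.

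Thus there are finitely many collision times. At each of them $K_\alpha$, $A_\alpha$ and the momenta not involved in the collision are continuous. By Lemma \ref{L:eject}(i), both one-sided limits of $y_\alpha/|y_\alpha|$ for a colliding pair equal $-A_\alpha/Z_\alpha$. So $x(t)$ is a regularized solution.

For $s<t$ in $I$, let $E$ be the set of $z\in\calG_{t-s}$ whose solution stays in $O$ up to time $t-s$. Along each of these solutions $\beta$ has a positive lower bound. If $\gamma(s)=\Theta(z)$ with $z\in E$, uniqueness shows that $\gamma$ follows this solution as long as $\gamma\neq0$. It therefore cannot reach $0$ during $[s,t]$, and $\gamma(t)=\Theta(\Phi_{t-s}(z))$. We conclude that
\be\label{local}
 \mu_t\ge(\Phi_{t-s})_\#(\mu_s|_E).
\ee
{\bf Step 3: Passage from one chart to the next}\\[1mm]
Let $t>0$ and $z\in\calG_t$. There are non-collision times $0=t_0<t_1<\dots<t_l=t$, the intermediate ones rational, such that on each $[t_j,t_{j+1}]$ the solution stays in one of our countably many chart domains. Split $\calG_t$ into countably many disjoint Borel sets $E_m$, on each of which the same times and charts can be used. Iterating \eqref{local} gives $\mu_t\ge(\Phi_t)_\#(W^0|_{E_m})$. These measures are mutually singular, because $\Phi_t$ is Borel and injective. So $\mu_t$ dominates their sum, which is \eqref{lower}.\qed

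\section{No return from infinity}

By \eqref{Mdot}, the observable $M$ is increasing up to a bounded error, and it tends to $+\infty$ on escaping orbits. We need a quantum counterpart which remains valid after the escape time, when nothing is known about the state except \eqref{crude}. We use a symmetrized commutator expansion of the kind employed in scattering theory \cite{DG}. Its error is $\eps^2$ times the kinetic energy, which is exactly what \eqref{crude} controls.

Fix $R$, take $h$ from Lemma \ref{L:convex}, and put
$$
 \hat M=\tfrac12(\nabla h\cdot\hat p+\hat p\cdot\nabla h),\qquad Q(u,u')=\langle\hat pu,\nabla^2h\,\hat pu'\rangle .
$$
If $\varphi_r$ is the flow of $\nabla h$, then $\hat M$ is the self-adjoint generator of the group
\be\label{group}
 e^{is\hat M}u=(\det D\varphi_{\eps s})^{1/2}\,u\circ\varphi_{\eps s}.
\ee
Choose a real even $\gamma\in\Ce_0^\infty(-\frac12,\frac12)$ such that $g(r)=\int\gamma(s)e^{isr}\d s$ satisfies $\int_0^\infty g^2=1$. The function $\phi(r)=\int_0^rg^2$ is odd and increases from $-1$ to $1$.

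\begin{lemma}\label{L:mono}
Let $F_\lambda=\phi(\hat M/\lambda)$ and $v(t)=g(\hat M/\lambda)\Psieps(t)$. With $C$ independent of $\eps$, $t$ and $\lambda\ge1$,
$$
 \Bigl|\frac{\dd}{\dd t}\langle\Psieps,F_\lambda\Psieps\rangle-\frac1\lambda Q(v,v)\Bigr|\le\frac C\lambda .
$$
\end{lemma}
{\bf Proof} As forms on $\H^2$,
$$
 \tfrac i\eps[\Heps,\hat M]=Q-\nabla h\cdot\nabla U-\tfrac{\eps^2}4\Delta^2h,
$$
and the last two terms are bounded. Write $\Psi=\Psieps(t)$, $\calU_s=e^{is\hat M/\lambda}$ and $q(a,b)=Q(\calU_{-a}\Psi,\calU_b\Psi)$. The group $\calU_s$ is strongly continuous on $\H^2$. Differentiating $\langle\calU_{-\sigma}\Psi,\Heps\calU_{s-\sigma}\Psi\rangle$ in $\sigma$ and integrating from $0$ to $s$ gives
$$
 \frac{\dd}{\dd t}\langle\Psi,\calU_s\Psi\rangle=\frac{is}\lambda\Bigl(\int_0^1q(\tau s,(1-\tau)s)\d\tau+O(1)\Bigr).
$$
With $k=\gamma*\gamma$ we have $\phi(r)=\int k(s)(e^{isr}-1)(is)^{-1}\d s$. Therefore
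\begin{align}
 \lambda\frac{\dd}{\dd t}\langle\Psi,F_\lambda\Psi\rangle&=\int k(s)\int_0^1q(\tau s,(1-\tau)s)\d\tau\d s+O(1),\label{av1}\\
 Q(v,v)&=\iint\gamma(a)\gamma(b)\,q(a,b)\d a\d b .\label{av2}
\end{align}

For $|s|,|\sigma|\le1$ and $u_\pm=\calU_{\pm s/2}\Psi$ we have
$$
 q(\tfrac s2+\sigma,\tfrac s2-\sigma)=Q(\calU_{-\sigma}u_-,\calU_{-\sigma}u_+).
$$
By \eqref{group} and a change of variables, this is the integral of a sesquilinear expression in $(u_-,\hat pu_-)$ and $(u_+,\hat pu_+)$. Its coefficients depend on $\sigma$ only through the flow time $\eps\sigma/\lambda$, and have bounded derivatives in that variable. Hence, by \eqref{crude},
$$
 \bigl|\partial_\sigma^2\,q(\tfrac s2+\sigma,\tfrac s2-\sigma)\bigr|\le C\frac{\eps^2}{\lambda^2}\bigl(1+\|\hat p\Psi\|\bigr)^2\le C .
$$
Both averages \eqref{av1} and \eqref{av2} are symmetric in the two arguments of $q$, so the term linear in $\sigma$ cancels in each. Both therefore equal $\int k(s)\,q(\frac s2,\frac s2)\d s+O(1)$.\qed
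\\[2mm]
{\bf Proof of Theorem \ref{main} (ii)} We may assume that our subsequence realizes the upper limit in question, which we call $\ell$. Since $h$ is constant on the ball of radius $R$, the self-adjoint operator $F_\lambda$ annihilates functions supported in that ball. Also $\|F_\lambda\|\le1$. Thus
$$
 \langle\Psieps(t),F_\lambda\Psieps(t)\rangle\le1-\int_{|x|<R}|\Psieps(x,t)|^2\d x .
$$
Moreover $\|F_\lambda\Op(a_n)\|\le C_n/\lambda$, because $|\phi(r)|\le C|r|$. By \eqref{tight0}, $\limsup_\eps\|F_\lambda\Psieps^0\|\to0$ as $\lambda\to\infty$.

Integrate Lemma \ref{L:mono} over $[0,t]$, and use Lemma \ref{L:symbol}(ii),(iii) and Fatou's lemma. With the nonnegative function $G_\lambda=\lambda^{-1}g(M/\lambda)^2\,p\cdot\nabla^2h\,p$ we obtain, as $\lambda\to\infty$,
$$
 1-\ell+o(1)\ge\int_0^t\int_\calP G_\lambda\d\mu_s\d s\ge\int_{\calE_t}\int_0^{T(z)}G_\lambda(\Phi_s(z))\d s\d W^0(z).
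$$
The second inequality is \eqref{lower}; note that $z\in\calG_s$ for all but countably many $s<T(z)$.

By \eqref{Mdot}, $G_\lambda\ge\frac{\dd}{\dd s}\phi(M/\lambda)-C/\lambda$ along an orbit. For $z\in\calE_t$ we have $M\to+\infty$ by Lemma \ref{L:flow}. So the inner integral is at least $1-\phi(M(z)/\lambda)-Ct/\lambda$. Letting $\lambda\to\infty$ gives $1-\ell\ge W^0(\calE_t)$.\qed
\\[2mm]
{\bf Proof of Theorem \ref{main} (iii), (iv)} Let $\widetilde W$ and $\rho$ be limits of $\Weps(t)$ and $|\Psieps(t)|^2$ along a common sequence. By (i), $\widetilde W\ge W(t)$, and $W(t)$ has mass $W^0(\calG_t)$. By (ii),
$$
 \widetilde W(\R^{2d})\le\rho(\R^d)\le1-W^0(\calE_t)=W^0(\calG_t)+W^0(\calB_t\cup\calM_t).
$$
This is the first claim of (iii). If the last term vanishes, then $\widetilde W=W(t)$ and $\rho$ is its $x$-marginal, so the whole families converge.

If $W^0(\calB_t)>0$, then $t$ is an atom of the distribution of the $n$-th collision time for some $n$. There are only countably many such $t$. The rest of (iv) follows from Lemma \ref{L:null}.\qed

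\section{Non-uniqueness at a triple collision}

The classical mechanism here is McGehee's \cite{Mc74}: an orbit which narrowly misses a triple collision can leave at an arbitrarily high speed. For collinear helium see also \cite{San}. We prove what we need.
\\[2mm]
{\bf Proof of Theorem \ref{sharp}} On the invariant set $x_2=-x_1$ the motion is Keplerian with charge $7/4$. Let $z_0$ and $z_1$ be the phase points at times $0$ and $2$ of the zero-energy path
$$
 x_1=-x_2=(63/8)^{1/3}|t-1|^{2/3}e_1 .
$$
Then $z_0\in\calM_1$. Kepler parabolas with small angular momentum provide points $z'_k\to z_0$ in $\calG_2$ with $\Phi_2(z_k')\to z_1$.
\\[2mm]
{\bf Step 1: A collinear zero-energy solution}\\[1mm]
Put $x_1=\varrho\,|\cos(\theta+\frac\pi4)|\,e_1$ and $x_2=-\varrho\,|\sin(\theta+\frac\pi4)|\,e_1$. Reflection at a binary collision corresponds to $\theta$ passing through $\frac\pi4+\frac\pi2\mathbb Z$. We have $U=-v_*^2c(\theta)/(2\varrho)$ with $v_*^2=7\sqrt2$. Here $c$, and the comparison function $c_0$, are $\frac\pi2$-periodic and given on $|\theta|<\frac\pi4$ by
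$$
 c_0=\frac{\cos\theta}{\cos2\theta},\qquad c=c_0+\frac{\sin^2\theta}{7\cos\theta\cos2\theta}.
$$
Note that $1\le c_0\le c\le\frac87c_0$, and $\dd c/\dd\theta>0$ on $(0,\frac\pi4)$.

Let $w=\varrho^{1/2}\dot\varrho/v_*$, and let primes denote derivatives in the time $\tau$ defined by $\dd\tau=v_*\varrho^{-3/2}\dd t$. At zero energy,
\be\label{mcg}
 w^2+\theta'^2=c,\qquad w'=\tfrac12\theta'^2,\qquad \theta''=\tfrac12\tfrac{\dd c}{\dd\theta}-\tfrac12w\theta',\qquad\varrho'=w\varrho ,
\ee
and $w$ is continuous at collisions. The point $\theta=\theta'=0$, $w=-1$ is a saddle. Its positive eigenvalue solves $\lambda^2-\frac\lambda2=\frac32+\frac17$, so $\lambda>\frac32$. Let $x(t)$ be a regularized solution on the branch $\theta>0$ of its unstable manifold. Initially $w+1\sim\lambda\theta^2/4$.

We claim that $w$ eventually exceeds $1$. While $|w|<1$, the angle $\theta$ increases and $\dd w/\dd\theta=\frac12\sqrt{c-w^2}$. With $\sigma(s)=\mathrm{sgn}(s)|s|^{1/2}$, the function
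$$
 w_0(\theta)=-2^{-3/4}\bigl(\sigma(\cos(\theta+\tfrac\pi4))+\sigma(\sin(\theta+\tfrac\pi4))\bigr)
$$
solves the same equation on $(0,\pi)$ with $c_0$ in place of $c$. It satisfies $w_0+1\sim\frac38\theta^2$ at $0$ and $1-w_0\sim\frac38(\pi-\theta)^2$ at $\pi$. So $w>w_0$ initially, and $w\ge w_0$ as long as $w<1$, by comparison.

Suppose that $w<1$ throughout. Then $\tau$ is unbounded above, by Lemma \ref{L:flow}, and $\theta$ increases to some $\theta_1\le\pi$. Since $\liminf\theta'=0$, we get $c(\theta_1)=1$ and $w\to1$. Thus $\theta_1\in\{\frac\pi2,\pi\}$. The first value is impossible, because $w$ would increase by at most
$$
 \frac12\int_0^{\pi/2}\sqrt c\d\theta\le\frac12\sqrt{\frac87}\int_0^{\pi/2}\frac{\dd s}{\sqrt{\sin s}}\le\frac\pi2\sqrt{\frac87}<2 .
$$
For the second, the orbit would lie on the stable manifold of the saddle at $\theta=\pi$, $w=1$. There $1-w\sim\lambda(\pi-\theta)^2/4$, contradicting $w\ge w_0$. So $w$ reaches $1$ in finite time. Since the orbit is not an equilibrium, $w$ then exceeds $1$.

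Next, $w\to\infty$. Otherwise the solution is global, $\tau\to\infty$, and $\int^\infty\theta'^2\d\tau<\infty$. The angle stays away from $\frac\pi2\mathbb Z$, because $c\ge w^2$. Each passage through a small neighbourhood of a collision raises $w$ by a fixed amount, so there are finitely many passages. Eventually $\theta'$ is thus bounded, and $\dd c/\dd\theta$ has a fixed sign and is bounded away from zero. Integrating the equation for $\theta''$ gives a contradiction.
\\[2mm]
{\bf Step 2: Rescaling and superposition}\\[1mm]
The paths $x^\delta(t)=\delta^2x((t-1)/\delta^3)$ are regularized solutions. As $t\to-\infty$ we have $(\theta,\theta',w)\to(0,0,-1)$, so their phase points at time $0$ tend to $z_0$ as $\delta\to0$. Since $w\to\infty$, either $x(t)$ escapes in finite time or $\varrho(t)/t^{2/3}\to\infty$. Avoiding countably many $\delta$, we obtain points $z''_k\to z_0$ which either lie in $\calE_2$, or lie in $\calG_2$ and satisfy $|x(2,z''_k)|\to\infty$.

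Apply Theorem \ref{main} to Gaussian wave packets centred at $z_k'$ and at $z_k''$, and let $k=k(\eps)\to\infty$ slowly. This gives solutions $\Psieps'$ and $\Psieps''$, both with initial Wigner measure $\delta_{z_0}$. At time $2$ the first has Wigner measure $\delta_{z_1}$, and the second tends to zero in $\L^2_{loc}$. Their conserved scalar product therefore tends to zero. At time $0$ both satisfy $\Op(a)\Psi=a(z_0)\Psi+o(1)$, and hence so does $\sqrt s\,\Psieps'+\sqrt{1-s}\,\Psieps''$. After normalization this is the required family.\qed

\section{An a priori estimate near attractive binary collisions}\label{S:apriori}

It remains to prove Lemma \ref{L:apriori}. The $\L^2$ bound on $U\Psieps$ from \cite{AFG} is not available here. Instead we control the kinetic energy on time average, by the virial identity. Commuting the resolvent of a pair with the remaining potential costs one power of its momentum, while the virial identity gains two. This is what closes the estimate.
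\\[2mm]
{\bf Proof of Lemma \ref{L:apriori}} For $\alpha\in\bar J$ let $\hat\eta_\alpha=-i\eps\nabla_{y_\alpha}$. Let $\hat K_\alpha$ be the corresponding commuting self-adjoint energy operators, and $\calR_\alpha=(\hat K_\alpha-i)^{-1}$. The intersection of the domains of the $\hat K_\alpha$ is $\H^2(\R^d)$.

Choose a real $V\in\W^{2,\infty}(\R^d)$ such that $H_J=\sum_{\bar J}\hat K_\alpha+V$ agrees with $\Heps$ near $\supp\chi$. In this proof, $\calL=\partial_t+\frac i\eps H_J$, and all constants are independent of $\eps$.
\\[2mm]
{\bf Step 1: Estimates for one pair}\\[1mm]
Fix $\alpha\in J$, drop the index, and put $\|u\|_K=\|u\|+\|\hat Ku\|$. Hardy's inequality gives $\frac12\|\hat\eta u\|^2\le\|u\|\|\hat Ku\|+2Z\eps^{-1}\|u\|\|\hat\eta u\|$, so
\be\label{e1}
 \eps\|\hat\eta u\|\le C\|u\|_K .
\ee
For $w=y_j(1+|y|^2)^{-1/2}$ we have
$$
 \hat\eta^2(wu)=2w\hat Ku+2Z\frac w{|y|}u-2i\eps\nabla w\cdot\hat\eta u-\eps^2(\Delta w)u .
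$$
By \eqref{e1} the right side has norm at most $C\|u\|_K$. Using Plancherel's theorem, and then moving $w$ back to the left, we find
\be\label{e2}
 \|\min(|y|,1)\,\hat\eta^\gamma u\|\le C\|u\|_K\qquad\text{for all multi-indices }|\gamma|\le2 .
\ee

Let $\zeta\in\Ce_0^\infty(\R^3)$ be real and equal to $1$ near $\supp\chi_\alpha$, and let $D=\frac12(\zeta y\cdot\hat\eta+\hat\eta\cdot y\zeta)$. Then $\|Du\|\le C\|u\|_K$. As a form, $\frac i\eps[\hat K,D]$ equals $\hat\eta^2-Z/|y|=\frac12\hat\eta^2+\hat K$ near $y=0$, and it has bounded coefficients elsewhere. By \eqref{e2},
\be\label{e3}
 \Bigl|\langle u,\tfrac i\eps[\hat K,D]u\rangle-\tfrac12\|\hat\eta u\|^2\Bigr|\le C\|u\|_K^2 .
\ee
The commutator term is at most $2\eps^{-1}\|\hat Ku\|\|Du\|$. This improves \eqref{e1} to
\be\label{e4}
 \|\hat\eta u\|\le C\eps^{-1/2}\|u\|_K .
\ee
For a bounded Lipschitz function $f$ we have, in the sense of forms, $[\calR,f]=\frac{i\eps}2\calR(\hat\eta\cdot\nabla_yf+\nabla_yf\cdot\hat\eta)\calR$. Therefore
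\be\label{e5}
 \|[\calR,f]\|\le C\eps^{1/2}\|\nabla f\|_\infty .
\ee
For $\alpha=0$ we simply have $\|\hat\eta u\|\le C\|u\|_K$, so \eqref{e4} and \eqref{e5} hold as well.
\\[2mm]
{\bf Step 2: The virial estimate}\\[1mm]
Write $\|\cdot\|_I$ for the norm of $\L^2(I;\L^2)$. Call a family $v\in\Ce(I;\H^2)\cap\Ce^1(I;\L^2)$ \emph{admissible} if
$$
 \sup_I\Bigl(\|v\|+\sum_{\bar J}\|\hat K_\alpha v\|\Bigr)\le C,\qquad \|\calL v\|_I\le C(1+\|\hat pv\|_I).
$$
For such $v$ and $\alpha\in J$,
$$
 \frac{\dd}{\dd t}\langle v,D_\alpha v\rangle=\langle v,\tfrac i\eps[\hat K_\alpha,D_\alpha]v\rangle-\langle v,(\zeta y_\alpha\cdot\nabla_{y_\alpha}V)v\rangle+2\,\mathrm{Re}\langle\calL v,D_\alpha v\rangle .
$$
Integrating, using \eqref{e3} and summing over $\alpha$, we get
$$
 \|\hat pv\|_I^2\le C(1+\|\calL v\|_I)\le C(1+\|\hat pv\|_I).
$$
Moreover $Z_\alpha\||y_\alpha|^{-1/2}v\|^2=\frac12\|\hat\eta_\alpha v\|^2-\langle v,\hat K_\alpha v\rangle$. So every admissible family satisfies
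\be\label{e6}
 \|\hat pv\|_I+\sum_J\||y_\alpha|^{-1/2}v\|_I+\|\calL v\|_I\le C .
\ee
By \eqref{e6} and \eqref{e1}, admissibility is preserved under linear combinations and under multiplication by functions in $\Ce_0^\infty(\R^d)$.
\\[2mm]
{\bf Step 3: Localization of the solution}\\[1mm]
Let $\Pi=\prod_{\bar J}\calR_\alpha$ and $v=\Pi\chi\Psieps$. By Lemma \ref{L:symbol}(iii), $v$ has symbol $b_0$. We show that it is admissible. The first condition is clear, and
$$
 \calL v=\tfrac12\Pi(\hat p\cdot\nabla\chi+\nabla\chi\cdot\hat p)\Psieps+\tfrac i\eps[V,\Pi]\chi\Psieps .
$$
For $\alpha\in J$ the gradient $\nabla_{y_\alpha}\chi$ vanishes near $y_\alpha=0$. Applying \eqref{e2} to the adjoint operator shows that the first term is bounded.

For the second term, order $\bar J$ and denote partial products by $\Pi_{<\alpha}$ and $\Pi_{\ge\alpha}$. With $f_\alpha=\nabla_{y_\alpha}V$ we have $\frac i\eps[\hat K_\alpha,V]=f_\alpha\cdot\hat\eta_\alpha+O(\eps)$, and so
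\begin{align*}
 \tfrac i\eps[V,\Pi]&=\sum_{\bar J}\calR_\alpha\,\Pi_{<\alpha}\,f_\alpha\cdot\hat\eta_\alpha\,\Pi_{\ge\alpha}+O(\eps)\\
 &=\sum_{\bar J}\calR_\alpha\Bigl(f_\alpha\cdot\hat\eta_\alpha\Pi+[\Pi_{<\alpha},f_\alpha]\cdot\hat\eta_\alpha\Pi_{\ge\alpha}\Bigr)+O(\eps).
\end{align*}
By \eqref{e5} and \eqref{e4}, the commutator term has norm $O(\eps^{1/2})\,O(\eps^{-1/2})=O(1)$. Hence $\|\calL v\|\le C(1+\|\hat pv\|)$, as required.
\\[2mm]
{\bf Step 4: Application of the generators}\\[1mm]
Fix $\alpha\in\bar J$ and drop the index. We quantize the functions in \eqref{gens} by $\hat q=\hat\eta_j$ if $\alpha=0$, and otherwise by $\hat q=\zeta|y|^2\hat\eta_j$ or $\hat q=\zeta\hat A_j$. Here
$$
 \hat A_j=y_j\hat\eta^2-(y\cdot\hat\eta)\hat\eta_j+i\eps\hat\eta_j-Zy_j/|y|
$$
is Pauli's symmetric Runge--Lenz operator, which commutes with $\hat K$ away from $y=0$ for every value of $Z$ \cite{Pa}. We also allow $\hat q=1$. We claim that for $u,u'\in\H^2$,
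\begin{gather}
 \|\hat qu\|+\|\hat q^*u\|\le C\|u\|_K,\qquad \|[V,\hat q]u\|\le C\eps(\|u\|+\|\hat\eta u\|),\label{q1}\\
 |\langle\hat Ku',\hat qu\rangle-\langle\hat q^*u',\hat Ku\rangle|\le C\eps\|u'\|_K\|u\|_K.\label{q2}
\end{gather}
By density we may take $u,u'\in\Ce_0^\infty$. The bounds \eqref{q1} follow from \eqref{e1}, \eqref{e2} and $V\in\W^{2,\infty}$. The bound \eqref{q2} is trivial if $\hat q=1$ or $\alpha=0$. For $\hat q=\zeta|y|^2\hat\eta_j$, the operator $\eps^{-1}[\hat K,\hat q]$ has compactly supported coefficients of sizes $O(|y|)$, $O(\eps)$, $O(1)$ in orders $2$, $1$, $0$. So \eqref{e1} and \eqref{e2} apply again.

For $\hat q=\zeta\hat A_j$ we must rule out a contribution from $y=0$. The form
$$
 \omega(u',u)=\langle\hat Ku',\hat A_ju\rangle-\langle\hat A_ju',\hat Ku\rangle
$$
is zero if either argument vanishes near $y=0$. It is therefore unchanged when both arguments are multiplied by $\zeta(y/\delta)$. Its terms of order $Z^0$ and $Z^2$ cancel identically. After the cutoff, the terms linear in $Z$ are bounded, for fixed $\eps$, by a constant times
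$$
 \int_{|y|\le C\delta}\bigl(\delta^{-2}+\delta^{-1}|y|^{-1}\bigr)\dd y=O(\delta).
$$
Hence $\omega=0$. Using $\omega(\zeta u',u)=0$, the left side of \eqref{q2} equals $|\langle[\hat K,\zeta]u',\hat A_ju\rangle|$. Since $\nabla\zeta$ is supported in an annulus, \eqref{q2} follows from \eqref{e2}.

By \eqref{q1}, $G=(\hat K\pm i)^{-1}\hat q$ extends to a uniformly bounded operator on $\L^2$, with $\|\hat KGu\|\le C\|u\|_K$. It commutes with the other $\hat K_{\alpha'}$, and so it preserves $\H^2$. By \eqref{q2}, $\|[\hat K,G]u\|\le C\eps\|u\|_K$. Finally,
$$
 [V,G]=(\hat K\pm i)^{-1}\bigl([\hat K,V]\,G+[V,\hat q]\bigr).
$$
For admissible $v$ these facts give
$$
 \|\calL(Gv)\|_I\le C\bigl(1+\|\calL v\|_I+\|\hat pv\|_I+\|\hat pGv\|_I\bigr).
$$
By \eqref{e6}, $Gv$ is again admissible. By Lemma \ref{L:symbol}(iii), $G$ multiplies a symbol supported over $\supp\chi$ by $(K\pm i)^{-1}q$.

Starting from Step 3, we thus obtain for every $b\in\mathfrak A$ an admissible family with symbol $bb_0$. Multiply it by a cutoff which equals $1$ on $\supp\chi$ and is compactly supported in the part of $\Omega_J$ where $H_J=\Heps$. This does not change the symbol, and \eqref{e6} gives the asserted estimate.\qed

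\end{document}
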